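\documentclass[aps,pre,onecolumn,nofootinbib]{revtex4-1}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{proposition}{Proposition}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\EE}{\mathbb{E}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{Convergence of the lifespan method for the contact process in all dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The lifespan method locates an absorbing-state phase transition at the peak of the mean duration of the spreading runs that die before reaching a prescribed coverage. Its justification on lattices has rested on a scaling hypothesis and on simulations in one dimension [arXiv:1411.5835]. Here we prove, with no scaling hypothesis, that the method converges to the critical point of the contact process in every dimension, for every diverging coverage threshold. The error is bounded by a negative power of the height of the peak. It is polynomially small in the threshold for all moments of order larger than one, and for the mean lifespan in one dimension. The main step is a proof that the critical survival probability decays at least as a power of time in every dimension. To our knowledge, no rate of decay was available in dimensions two, three and four.
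\end{abstract}

\maketitle

\section{Introduction}

Many stochastic models of spreading have a configuration without activity, which the dynamics can enter but never leave. As the spreading rate increases, such models pass from certain extinction to possible survival \cite{Marro,Henkel}. The critical rate is rarely known exactly, and it is usually estimated on finite lattices. Every run on a finite lattice eventually dies, so the estimate requires a device such as quasi-stationary sampling \cite{deOliveira}.

Bogu\~n\'a \textit{et al.}~\cite{Boguna} introduced a different device for epidemics on networks. Runs start from one site, those that reach a given coverage are discarded, and the transition is placed at the maximum of the mean lifespan of the others. Mata \textit{et al.}~\cite{Mata} carried this lifespan (LS) method over to lattices. They derived its finite-size behavior from an assumed scaling form for the lifespan distribution, and tested the result on the one-dimensional contact process (CP) for three thresholds. The method has since been applied to non-Markovian dynamics \cite{Starnini}, and it has been reported to miss the endemic transition on some networks \cite{MataFerreira}. We know of no proof that it converges on any lattice.

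A polynomial rate of convergence calls for power-law bounds at the critical point. Bezuidenhout and Grimmett \cite{BG90} showed that the critical CP dies out in every dimension $d$, but obtained no rate. Duminil-Copin \textit{et al.}~\cite{DTT} proved polynomial decay for planar oriented percolation, and state that their proof extends to the CP in $d=1$. For sufficiently spread-out models in $d>4$, the survival probability decays as $1/t$ \cite{HH}. For \emph{undirected} percolation, polynomial decay in all dimensions was proved very recently by Feng \cite{Feng}, who also reports a claim of the same result by Demin. That proof depends on an inequality obtained by coloring undirected clusters, and it does not cover the CP.

In this paper we prove polynomial decay for the critical CP in every dimension, and deduce from it the convergence of the LS method. Three ingredients come from Feng's work (see also the account in Ref.~\cite{GLZ}): the use of scales at which the one-arm probability is nearly constant, a second-moment estimate over separated points, and a symmetrization argument. We also use an exploration in the manner of Kozma and Nitzan \cite{KN}, and an exponential transformation due to Swart \cite{Swart}. The main new point is that the separated points can be chosen by the infection itself, at stopping times. This replaces the undirected inequality.

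Section~\ref{sec:cp} defines the CP, and Sec.~\ref{sec:ls} defines the LS method and states the results. Section~\ref{sec:crit} proves the decay at the critical point. Section~\ref{sec:fss} derives the finite-size bounds, and Sec.~\ref{sec:concl} concludes.

\section{The contact process}
\label{sec:cp}

We consider the CP on $\Z^d$ and on the periodic lattice of side $L\ge3$, with $N=L^d$ sites. An infected site recovers at rate $1$ and infects each neighbor at rate $\lambda/2d$. We use the graphical representation \cite{Liggett}, in which each site carries independent Poisson processes of recovery symbols and of outgoing arrows. A \emph{path} moves forward in time, may follow arrows, and avoids recovery symbols. The set $X^A_t$ consists of the sites reached at time $t$ by paths from $A\times\{0\}$, and $\tau^A$ is its extinction time. We omit $A$ when $A=\{0\}$. The process \emph{restricted} to a region uses only the paths inside that region.

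On $\Z^d$ we write $\theta_t(\lambda)=\PP(\tau>t)$, $\theta_\infty(\lambda)=\PP(\tau=\infty)$ and $\lambda_c=\inf\{\lambda:\theta_\infty(\lambda)>0\}$. We also set $M_t=\EE|X_t|$ and $B_r=[-r,r]^d\cap\Z^d$. Rates lie in a fixed interval $[0,\lambda_{\max}]$ with $\lambda_{\max}>\lambda_c$. The positive constants $c$ and $C$ may change from line to line. They depend only on $d$, $\lambda_{\max}$ and the order of the moment considered.

An event is \emph{increasing} if it is preserved by adding arrows and removing recovery symbols. We use the following known facts.

(i) The process is monotone in $A$ and $\lambda$, and self-dual. Increasing events are positively correlated (the Harris--FKG inequality) \cite{Liggett}.

(ii) $\theta_\infty(\lambda_c)=0$ in every dimension \cite{BG90}.

(iii) Oriented site percolation in the plane has an infinite path with positive probability when the density of open sites is close enough to $1$. The same holds for dependence of a fixed finite range \cite{Durrett,LSS}.

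(iv) The expected number of chains of $r$ arrows from the origin within time $t$ is $(\lambda t)^r/r!$. The infection therefore travels a distance $r\ge e^2\lambda t$ within time $t$ with probability at most $e^{-r}$. In particular, $\EE|X_t|^2\le C(1+t)^{2d}$.

(v) At $\lambda_c$ one has $M_t\ge1$ for all $t$. Otherwise continuity in $\lambda$ and $M_{t+s}\le M_tM_s$ would give extinction above $\lambda_c$. By (iv) and Cauchy--Schwarz, $\theta_t(\lambda_c)\ge c(1+t)^{-2d}$. Hence
\begin{equation}
\limsup_{s\to\infty}\frac{\theta_{s+t}(\lambda_c)}{\theta_s(\lambda_c)}=1\qquad\text{for every }t.
\label{eq:subexp}
\end{equation}

\section{The lifespan method}
\label{sec:ls}

Start the CP on the periodic lattice from one site, and fix a threshold $K$ with $2\le K\le N$. A run is \emph{finite} if it infects fewer than $K$ distinct sites, and \emph{endemic} otherwise. For real $q\ge1$ let
\begin{equation}
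\av{\tau^q}_\lambda=\EE[\tau^q\mid\text{finite}].
\end{equation}
This is a continuous function of $\lambda$. Let $h_p$ be its maximum on $[0,\lambda_{\max}]$, and let $\lambda_p$ be any point where the maximum is attained.

Reference~\cite{Mata} takes $K=c_{\rm th}N$. It predicts that $h_p$ grows and $|\lambda_p-\lambda_c|$ vanishes as powers of $N$. The predicted exception is $q=1$ when the survival exponent $\delta$, defined by $\theta_t(\lambda_c)\sim t^{-\delta}$, equals $1$; the growth is then logarithmic. We prove the corresponding inequalities without assuming that any exponent exists.

\begin{theorem}
\label{th:ls}
For every $d\ge1$ and $q\ge1$ there are $\alpha,\omega>0$ such that the following hold for all $L\ge3$ and $2\le K\le N$.

(a) If $|\lambda-\lambda_c|\ge L^{-\alpha/4}$, then $\av{\tau^q}_\lambda\le C|\lambda-\lambda_c|^{-q/\alpha}$.

(b) The height of the peak satisfies $h_p\ge c\ln K$. If $q>1$ or $d=1$, then $h_p\ge cK^{\omega}$.

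(c) The position of the peak satisfies
\begin{equation}
|\lambda_p-\lambda_c|\le L^{-\alpha/4}+C\,h_p^{-\alpha/q}.
\label{eq:main}
\end{equation}
In particular, $\lambda_p\to\lambda_c$ whenever $K\to\infty$. The error is at most a negative power of $K$ if $q>1$ or $d=1$, and at most $C(\ln K)^{-\alpha}$ in the remaining case.
\end{theorem}

The proof rests on the following result for the infinite lattice.

\begin{theorem}
\label{th:crit}
For every $d\ge1$ there is $a\in(0,1]$ such that, for all $r,t\ge1$,
\begin{align}
&\PP_{\lambda_c}(\text{the infection leaves }B_r)\le Cr^{-a},\label{eq:space}\\
&\theta_t(\lambda_c)\le Ct^{-a},\label{eq:time}\\
&\theta_\infty(\lambda)\le C(\lambda-\lambda_c)^a&&(\lambda>\lambda_c),\label{eq:holder}\\
&\theta_t(\lambda)\le2\exp[-c(\lambda_c-\lambda)^{1/a}t]&&(\lambda<\lambda_c).\label{eq:sub}
\end{align}
\end{theorem}

Thus, if the exponents $\delta$ and $\beta$ exist they are positive, and the subcritical correlation time diverges at most as a power.

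\section{Spreading at the critical point}
\label{sec:crit}

In this section $\lambda=\lambda_c$, except in Lemma~\ref{lem:grad}. Put $d'=\min(d,2)$, and let $|x|$ be the largest absolute value among the first $d'$ coordinates of $x$. Let $\Gamma$ be the group of signed permutations of these coordinates. Its order $g$ is $2$ or $8$. Let $R$ be the supremum of $|x|$ over the sites infected from the origin, and define
\begin{equation}
\pi(r)=\PP(R\ge r),\qquad Q(k)=\frac1k\sum_{r=0}^{k-1}\pi(r)^2 .
\end{equation}

\begin{proposition}
\label{prop:plateau}
There are an integer $J$ and a number $\eta>0$ such that $Q(k)>(1+\eta)\,\pi(800Jk)^2$ for all $k\ge1$.
\end{proposition}

This implies Eq.~\eqref{eq:space}. Indeed, $Q$ is nonincreasing, so for any integer $D>800J$
\[
Q(Dk)\le\frac{800J}{D}\,Q(k)+\pi(800Jk)^2\le\Big(\frac{800J}{D}+\frac1{1+\eta}\Big)Q(k).
\]
For large $D$ the factor is smaller than $1$. Hence $Q(r)$, and with it $\pi(r)^2\le Q(r)$, decays polynomially. The probability of leaving $B_r$ is at most $d\,\pi(r)$.

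To prove the proposition, we take $J$ large and $\eta$ small and suppose that, for some $k$,
\begin{equation}
Q(k)\le(1+\eta)\,\pi(2\ell)^2,\qquad\text{where } n=4Jk,\quad \ell=100n.
\label{eq:plateau}
\end{equation}
We show that the process then survives, which contradicts fact (ii).

\subsection{Marks placed at stopping times}

A sequence of \emph{marks} consists of space-time points $(y_i,s_i)$, $i=1,\dots,n$, with three properties:
\begin{itemize}
\item $s_1\le\dots\le s_n$ are bounded stopping times;
\item $y_i$ is determined by $\mathcal F_{s_i}$, the history up to time $s_i$;
\item one fixed coordinate among the first $d'$ takes $n$ different values at $y_1,\dots,y_n$. We call these values the \emph{levels}.
\end{itemize}
For an event $E$ depending on positive times, $E(y,s)$ denotes its translate by $(y,s)$.

\begin{lemma}
\label{lem:marks}
Let $n=4Jk$, $\eta>0$ and $0<\kappa\le1$. Let $E,F,G$ be increasing events such that $E$ is $\Gamma$-invariant and
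\[
E\subset\{R\ge k\},\qquad Q(k)\le(1+\eta)\PP(E)^2,\qquad
E\subset G\cup\bigcup_{\sigma\in\Gamma}\sigma F,\qquad \PP(G)\le(1-\kappa)\PP(E).
\]
Give each mark a symmetry $\sigma_i\in\Gamma$ determined by $\mathcal F_{s_i}$. Call the mark successful if $(\sigma_iF)(y_i,s_i)$ occurs. Then
\begin{equation}
\PP(\text{no mark is successful})\le\Big[\frac g\kappa\Big(\frac1J+\sqrt{2\eta}\Big)\Big]^{1/g}.
\label{eq:marks}
\end{equation}
The bound also holds conditionally on the Poisson processes of the sites outside a set $W$, provided the translates of $E$, $\sigma F$ and $\{R\ge k\}$ to all possible marks depend only on $W$.
\end{lemma}

\begin{proof}
Divide the marks into $J$ consecutive groups of size $4k$, and write $E_i=E(y_i,s_i)$.

\emph{Step 1: concentration.} Fix a group, and let $Z$ count its marks for which $E_i$ occurs. By the strong Markov property, $\EE Z=4k\,\PP(E)$.

Let $R_i$ be the translate of $R$ to the $i$th mark. For $i<j$, let $r_{ij}$ be the smaller of $k$ and the integer part of half the distance between the two levels. Given $\mathcal F_{s_j}$, the number $r_{ij}$ is known. The events $\{R_i\ge r_{ij}\}$ and $\{R_j\ge r_{ij}\}$ then depend on the future of disjoint sets of sites, and the second has probability $\pi(r_{ij})$. Therefore
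\[
\PP(E_i\cap E_j)\le\EE\big[\mathbf 1\{R_i\ge r_{ij}\}\,\pi(r_{ij})\big].
\]
The $r_{ij}$ may depend on the cluster of the $i$th mark. However, the levels are distinct, so the $m$th smallest of the $r_{ij}$, for $j>i$ in the group, is always at least $\lfloor m/4\rfloor$. The function $r\mapsto\mathbf 1\{R_i\ge r\}\pi(r)$ is nonincreasing. We can thus replace the ordered $r_{ij}$ by $\lfloor m/4\rfloor$ before taking the expectation. Including $j=i$ as the term $m=0$, we obtain
\[
\sum_{j\ge i}\big[\PP(E_i\cap E_j)-\PP(E)^2\big]\le\sum_{m=0}^{4k-1}\big[\pi(\lfloor m/4\rfloor)^2-\PP(E)^2\big]\le4k\eta\,\PP(E)^2 .
\]
The terms added to complete the middle sum are nonnegative, because $\PP(E)\le\pi(k)$. It follows that
\begin{equation}
\operatorname{Var}Z\le2\eta\,(\EE Z)^2.
\label{eq:var}
\end{equation}

\emph{Step 2: symmetrization.} This step follows Feng \cite{Feng,GLZ}, with the event $G$ added. For a decreasing event $D$ put $\Delta(D)=\PP(D)-\PP(D\mid E)$, which is nonnegative by Harris--FKG. For decreasing $D$ and $D'$,
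\[
\Delta(D\cap D')=\Delta(D)+\Delta(D')-\Delta(D\cup D')\le\Delta(D)+\Delta(D').
\]
Suppose that $D$ is disjoint from one of the events $\sigma F$, and let $D^*=\bigcap_\sigma\sigma D$. Then $D^*\cap E\subset D^*\cap G$, so $\PP(D^*\cap E)\le(1-\kappa)\PP(D^*)\PP(E)$. Since $\Delta(\sigma D)=\Delta(D)$, we get
\begin{equation}
g\,\Delta(D)\ge\Delta(D^*)\ge\kappa\,\PP(D^*)\ge\kappa\,\PP(D)^g .
\label{eq:sym}
\end{equation}

\emph{Step 3: summation over groups.} Let $D_j$ be the event that no mark in the first $j$ groups is successful, with $D_0$ the sure event. It need not be monotone, since the positions of the marks depend on the configuration.

Take a mark $i$ in group $j$ and condition on $\mathcal F_{s_i}$. All marks up to the $i$th are then fixed. So
\[
D'=D_{j-1}\cap\{\text{mark $i$ is not successful}\}
\]
is a decreasing event of the configuration after time $s_i$. Apply Eq.~\eqref{eq:sym} to it, centered at $(y_i,s_i)$, and take expectations. Jensen's inequality and $D_j\subset D'\subset D_{j-1}$ give
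\[
\frac\kappa g\,\PP(D_j)^g\le\PP(D_{j-1})-\frac{\PP(D_j\cap E_i)}{\PP(E)} .
\]
Averaging over the marks of group $j$ and using Eq.~\eqref{eq:var},
\[
\frac\kappa g\,\PP(D_J)^g\le\PP(D_{j-1})-\EE\Big[\mathbf 1_{D_j}\frac{Z}{\EE Z}\Big]\le\PP(D_{j-1})-\PP(D_j)+\sqrt{2\eta}.
\]
Averaging over $j$ yields Eq.~\eqref{eq:marks}.

For the conditional statement, include the processes outside $W$ in $\mathcal F_0$. Given $\mathcal F_{s_i}$, the events $D'$ and $E_i$ depend only on the future in $W$, whose law is unchanged. Equation~\eqref{eq:sym} holds for any decreasing event under the unconditioned law, so the same steps apply.
\end{proof}

Below, the marks are the first infections of new levels in some region, and there may be fewer than $n$ of them. We then keep those that occur by a time $t_*$, and complete the sequence at time $t_*$ with arbitrary points on unused levels of the region. Letting $t_*\to\infty$ if needed, Eq.~\eqref{eq:marks} bounds the probability that $n$ true marks occur and none is successful.

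\subsection{Dimensions $d\ge2$}

Assume Eq.~\eqref{eq:plateau}. We identify a subset of $\Z^2$ with the set of sites that project onto it, and write $\square_r=[-r,r]^2$. Start the process from $A_0=\{0,e_1,\dots,2ne_1\}$ and restrict it to some region. Let $S$ be the projection of the set of sites ever infected. This set is connected and has diameter at least $2n$.

\emph{One step.} Let $H=\{\ell\}\times[0,\ell]$. Apply Lemma~\ref{lem:marks} with $E=\{R\ge\ell\}$, $G=\emptyset$ and $\kappa=1$. Take for $F$ the event that a path from the origin stays in $\{|x|<\ell\}$ until it reaches $H$.

If $S$ meets $p+\square_n$, then one of the two coordinates takes at least $n$ values on $S\cap(p+\square_{2n})$. For each coordinate, take as marks the first infections of new levels in $p+\square_{2n}$. For every $\sigma\in\Gamma$ we obtain
\begin{equation}
\PP\big(S\text{ meets }p+\square_n\text{ but misses }p+\square_{2n}+\sigma H\big)\le2\big[8(1/J+\sqrt{2\eta})\big]^{1/8}.
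\label{eq:step}
\end{equation}
This requires $p+\square_{\ell+2n}$ to lie in the region. It remains true after conditioning on any Poisson processes outside that square.

\emph{Steering.} For $v\in\Z_+^2$ define the center $z_v=20\ell v$, the block $W_v=z_v+[-10\ell,10\ell)^2$ and the core $T_v=z_v+\square_{2\ell}$. Let $U_m$ be the union of the blocks with $v_1+v_2<m$. Fix $v$ with $v_1+v_2=m$, and a \emph{child} $w\in\{v+e_1,v+e_2\}$. Restrict the process to $U_m\cup W_v\cup W_w$.

Suppose that the event in Eq.~\eqref{eq:step} fails for all $\sigma$ and all $p\in n\Z^2$ within distance $4\ell$ of the segment $[z_v,z_w]$. Then, from any $x\in S$ within distance $3\ell$ of the segment and for any $\sigma$, we can move to a point of $S$ in $x+\sigma H+\square_{3n}$.

Start at $x\in S\cap T_v$ and write $y=x-z_w$. While $|y|>2\ell$, choose $\sigma$ so that the step of length $\ell$ reduces the coordinate of $y$ of larger absolute value, and the transverse step is directed toward zero. Each move lowers
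\[
\max(|y_1|,\ell)+\max(|y_2|,\ell)
\]
by at least $\ell-6n=0.94\ell$. This quantity is initially at most $24\ell$, so there are at most $24$ moves. Each of the four numbers $\max(\pm y_i,\ell)$ grows by at most $3n$ per move. The walk therefore stays within distance $3\ell$ of the segment, and it ends in $T_w$.

The number of pairs $(p,\sigma)$ is bounded by an absolute constant. Let $\mathcal F(U)$ be generated by the Poisson processes of the sites of $U$, at all times. Given $\zeta>0$, we can take $J$ large and $\eta$ small so that
\begin{equation}
\PP\big(S\text{ meets }T_v\text{ but misses }T_w\mid\mathcal F(U_m)\big)\le\zeta^2 .
\label{eq:glue}
\end{equation}

\emph{Exploration.} As in Ref.~\cite{KN}, we classify blocks by conditional probabilities. Let $v_1+v_2=m$.
\begin{itemize}
\item Call $v$ \emph{promising} if, given $\mathcal F(U_m)$, the process restricted to $U_m\cup W_v$ reaches $T_v$ with probability at least $1-\zeta$.
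\item Call $v$ \emph{good} if, for both children $w$, given $\mathcal F(U_m\cup W_v)$, the process restricted to $U_m\cup W_v\cup W_w$ reaches $T_w$ with probability at least $1-\zeta$.
\end{itemize}
The block $v=0$ is promising, and the children of a good block are promising.

By Eq.~\eqref{eq:glue} and Markov's inequality, the probability that $T_v$ is reached inside $U_m\cup W_v$ while the condition for a given child fails is at most $\zeta$. Hence, given $\mathcal F(U_m)$, a promising block is good with probability at least $1-3\zeta$. Given $\mathcal F(U_m)$, whether $v$ is good depends only on the processes in $W_v$. These events are therefore conditionally independent along the diagonal $v_1+v_2=m$.

The promising blocks thus dominate the cluster of the origin in oriented site percolation of density $1-3\zeta$. For small $\zeta$, fact (iii) shows that every diagonal contains a promising block with probability bounded below. So the infection from $A_0$ reaches arbitrarily large distances with probability bounded below. By fact (iv) it survives with positive probability, contradicting fact (ii).

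\subsection{Dimension $d=1$}

Here time serves as the second direction. Assume Eq.~\eqref{eq:plateau} and fix a small $\kappa>0$. By continuity, there is a time $T$ such that the event
\[
G_0=\{\text{the infection reaches }\pm\ell\text{ by time }T\}
\]
has probability $(1-\kappa)\pi(2\ell)$.

\emph{Horizontal crossings.} Apply Lemma~\ref{lem:marks} with $E=G_0$ and $G=\emptyset$, taking for $F$ the event of reaching $+\ell$ by time $T$. Its hypotheses hold with $\eta'=(1+\eta)(1-\kappa)^{-2}-1$ in place of $\eta$. The resulting bound is
\[
\zeta_1=\big[2(1/J+\sqrt{2\eta'})\big]^{1/2}.
\]
Start from $\{-n,\dots,0\}$. If a site $x\ge0$ has been infected by time $s$, so have $x-n+1,\dots,x$. Use their first infections as marks. A successful mark ensures that $x+\ell/2$ is infected by time $s+T$. Iterating, a path crosses $[0,16\ell]$ from left to right within time $32T$ with probability at least $1-32\zeta_1$.

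\emph{Vertical crossings.} Now take $E=\{R\ge2\ell\}$ and $G=G_0$. Let $F$ be the event that some path from the origin is in $(-\ell,\ell)$ at time $T$ and stays in $(-2\ell,2\ell)$ until it reaches $+2\ell$, at a later time. On $E\setminus G_0$, either $F$ or its reflection occurs. The lemma gives the bound
\[
\zeta_2=\big[(2/\kappa)(1/J+\sqrt{2\eta})\big]^{1/2}.
\]
Restrict the process to $[-4\ell,4\ell]$, initially fully infected. Let $V_s$ be the event that at least $n$ distinct sites of $[-2\ell,2\ell]$ are infected at times $\ge s$. Use the first $n$ of them as marks, directed to the left if $y_i\ge0$ and to the right otherwise.

A successful mark at $y\ge0$ infects every site of $[y-2\ell,y-\ell]\subset[-2\ell,2\ell]$ at times $\ge s+T$. The case $y<0$ is symmetric. Hence $\PP(V_s\setminus V_{s+T})\le\zeta_2$. Since $V_0$ is certain, a path stays in an interval of width $8\ell$ for a time $96T$ with probability at least $1-96\zeta_2$.

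\emph{Gluing.} Choosing $\kappa$ small, and then $J$ large and $\eta$ small, makes both $\zeta_1$ and $\zeta_2$ as small as we wish. Put $t=32T$ and $I_i=[8\ell i,8\ell(i+1)]$. For $i+j$ even and $j\ge0$, declare $(i,j)$ open if both of the following hold:
\begin{itemize}
\item a path stays in $I_i$ throughout $[2jt,(2j+3)t]$;
\item during $[(2j+2)t,(2j+3)t]$, one path crosses $I_i\cup I_{i+1}$ from left to right, and one crosses $I_{i-1}\cup I_i$ from right to left.
\end{itemize}
Nearest-neighbor paths that exchange their order must meet. So if $(i,j)$ and $(i\pm1,j+1)$ are open, the corresponding crossing meets first the vertical path of $(i,j)$ and then that of $(i\pm1,j+1)$. The open sites have finite-range dependence and density close to $1$. By fact (iii) there is an infinite infection path with positive probability, again contradicting fact (ii). This proves Proposition~\ref{prop:plateau} and Eq.~\eqref{eq:space}.

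\subsection{From distance to time}

It remains to exclude runs that live very long in a small region. Let $G_t(y)=\PP(y\in X_t)$.

\begin{lemma}
\label{lem:grad}
On $\Z^d$ or on the periodic lattice, for any $\lambda>0$ and any neighboring sites $y,y'$,
\begin{equation}
|G_T(y)-G_T(y')|\le\Big(\frac{2d}{\lambda T}\max_{s\le T}M_s\Big)^{1/2}.
\end{equation}
\end{lemma}

\begin{proof}
Write $y'=y-e$ and $f_s(A)=\PP(y\in X^A_{T-s})$. Put $\partial_s(x)=f_s(X_s\cup\{x+e\})-f_s(X_s)$. The martingale $f_s(X_s)$ takes values in $[0,1]$. Its jumps at arrows in the direction $e$ contribute to its quadratic variation, so
\[
\frac{\lambda}{2d}\int_0^T\EE\sum_{x\in X_s}\partial_s(x)^2\,ds\le1 .
\]
By duality, $f_s(A)$ is the probability that $A$ meets a random set. A union bound gives
\[
f_s(X_s+e)-f_s(X_s)\le\sum_{x\in X_s}\partial_s(x).
\]
By translation invariance, the left side has expectation $G_T(y')-G_T(y)$ for every $s$. Average over $s\in[0,T]$ and apply Cauchy--Schwarz. Exchanging $y$ and $y'$ completes the proof.
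\end{proof}

Let $T=C_1r^{3d+2}$, and let $p$ be the probability that the critical process leaves $B_r$ by time $T$. We claim that $p\ge c_1T^{-2d}$ when $C_1$ is large and $c_1$ is small.

Suppose not. By fact (iv) and Cauchy--Schwarz, the runs that leave $B_r$ contribute at most $1/2$ to $M_s$ for $s\le T$. Hence $M_s\le2|B_r|$, and fact (v) gives a site $y\in B_r$ with $G_T(y)\ge1/(2|B_r|)$. Apply Lemma~\ref{lem:grad} along $2r+1$ steps in one direction. For large $C_1$ we find a site $y'\notin B_r$ with $G_T(y')\ge1/(4|B_r|)$. Since $p\ge G_T(y')$, this is a contradiction.

Now follow one infected site from each multiple of $T$, and use the claim with $2r$ in place of $r$ and $T=C_1(2r)^{3d+2}$. If the site lies in $B_r$, its descendants leave $B_r$ in the next period with probability at least $c_1T^{-2d}$. Therefore
\[
\theta_t(\lambda_c)\le\PP(\text{the infection leaves }B_r)+\exp\big(-c_1\lfloor t/T\rfloor T^{-2d}\big).
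\]
Choose $r$ so that $T$ is of order $t^{1/(2d+2)}$. Then Eq.~\eqref{eq:space} gives Eq.~\eqref{eq:time}, after decreasing $a$.

\section{Finite-size bounds for the lifespan method}
\label{sec:fss}

\subsection{Comparison of two infection rates}

The next lemma is a finite-time form of the transformation used by Swart \cite{Swart}.

\begin{lemma}
\label{lem:tilt}
On $\Z^d$, let $0<\lambda<\lambda'$ and $u_t(A)=\PP_\lambda(\tau^A>t)$. For all finite $A$ and all $s,t\ge0$,
\begin{equation}
\PP_{\lambda'}\big(\tau^A\le t\lambda/\lambda'\big)\le(\lambda/\lambda')^{\,u_{t+s}(A)/\theta_s(\lambda)} .
\end{equation}
\end{lemma}

\begin{proof}
Put $\gamma=\ln(\lambda'/\lambda)$ and $h_r=u_{r+s}/\theta_s(\lambda)$. Adding one site to $A$ increases $h_r(A)$ by an amount in $[0,1]$. The backward equation reads $\partial_rh_r=\mathcal I-\mathcal R$. Here $\mathcal I\ge0$ is the sum of these increments over infections, and $\mathcal R\ge0$ is the sum over recoveries, each weighted by its rate.

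Let $Y$ be the process whose infection rates are multiplied by $b_+=\gamma/(1-e^{-\gamma})$ and whose recovery rates are multiplied by $b_-=\gamma/(e^\gamma-1)$. For $x\in[0,1]$, convexity gives $e^{\pm\gamma x}-1\le(e^{\pm\gamma}-1)x$. The drift of $\exp[-\gamma h_{t-r}(Y_r)]$, divided by its value, is thus at most
\[
\gamma(\mathcal I-\mathcal R)-b_+(1-e^{-\gamma})\mathcal I+b_-(e^\gamma-1)\mathcal R=0 .
\]
This bounded process is therefore a supermartingale. It equals $1$ on the empty set, so $\PP(Y_t=\emptyset)\le e^{-\gamma h_t(A)}$. Finally, $b_+/b_-=\lambda'/\lambda$. Hence $Y$ is the CP of rate $\lambda'$ run at speed $b_-\ge\lambda/\lambda'$.
\end{proof}

Apply the lemma to the rates $\lambda_c<\lambda$ with $A=\{0\}$. Equation~\eqref{eq:subexp} then gives the known bound $\theta_\infty(\lambda)\ge1-\lambda_c/\lambda$ \cite{Swart}.

We combine it with a standard thinning argument. Write $\lambda=(1+x)\lambda_c$. Adding recovery symbols at rate $x$ to the process of rate $\lambda$ produces the critical process, run at speed $1+x$. A given path of duration $t$ avoids the new symbols with probability $e^{-xt}$. Hence $\theta_t(\lambda_c)\ge e^{-xt}\theta_\infty(\lambda)$. Taking $x=1/t$, we obtain both Eq.~\eqref{eq:holder} and
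\begin{equation}
\theta_t(\lambda_c)\ge\frac1{e(1+t)} .
\label{eq:lower}
\end{equation}

From now on $\eps=|\lambda-\lambda_c|$ and $\alpha=a/(2d+2)$. A run is finite if its first event is a recovery, so
\begin{equation}
\EE[\tau^q;\text{finite}]\le\av{\tau^q}_\lambda\le(1+\lambda)\,\EE[\tau^q;\text{finite}].
\label{eq:cond}
\end{equation}

\subsection{Below the critical point}

For $\lambda_c/2\le\lambda<\lambda_c$, Lemma~\ref{lem:tilt} with $\lambda'=\lambda_c$ gives, for every $s$,
\[
\frac{\theta_{t+s}(\lambda)}{\theta_s(\lambda)}\le\frac{-\ln[1-\theta_{t/2}(\lambda_c)]}{\ln(\lambda_c/\lambda)} .
\]
By Eq.~\eqref{eq:time}, the right side is at most $1/2$ for $t=C\eps^{-1/a}$. Iteration proves Eq.~\eqref{eq:sub}, and smaller rates follow by monotonicity. This completes the proof of Theorem~\ref{th:crit}.

The lifespan on the periodic lattice is stochastically smaller than on $\Z^d$. To see this, run the process on $\Z^d$ but suppress every infection of a site whose image on the periodic lattice is already occupied. The image of this smaller process is the periodic CP. Equations~\eqref{eq:sub} and \eqref{eq:cond} now give $\av{\tau^q}_\lambda\le C\eps^{-q/a}$. This proves Theorem~\ref{th:ls}(a) for $\lambda<\lambda_c$.

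\subsection{Above the critical point}

We may assume that $L$ is large. For bounded $L$ the function $\av{\tau^q}_\lambda$ is bounded, and the constants can be adjusted.

\begin{lemma}
\label{lem:late}
On the periodic lattice, for $\lambda>\lambda_c$, every initial set $A$ and $1\le t\le\sqrt L$,
\begin{equation}
\PP_\lambda(t<\tau^A\le2t)\le C\exp(-c\,\eps\,t^{\alpha}).
\end{equation}
\end{lemma}

\begin{proof}
We first work on $\Z^d$, with $\theta$ and $u$ evaluated at $\lambda_c$. Put $t_1=t^{1/(2d+2)}$ and $t'=2t\lambda/\lambda_c$. By Eq.~\eqref{eq:subexp}, we can choose $s$ with $\theta_{s+t'+t_1}\ge\theta_s/2$. Define $h(B)=u_{s+t'}(B)/\theta_s$, so that $h(B)\le|B|$.

For the critical process, the Markov property gives $\EE\,h(X_{t_1})\ge1/2$. Let $h_*=1/(4\theta_{t_1})$, which is at least $ct^\alpha$ by Eq.~\eqref{eq:time}. Values of $h(X_{t_1})$ below $h_*$ contribute at most $1/4$ to the expectation. By Cauchy--Schwarz,
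\[
\PP_{\lambda_c}\big(h(X_{t_1})\ge h_*\big)\ge\frac1{16\,\EE|X_{t_1}|^2}\ge c\,t_1^{-2d}.
\]
By Lemma~\ref{lem:tilt}, a set $B$ with $h(B)\ge h_*$ dies within time $2t$ at rate $\lambda$ with probability at most $\exp(-c\eps t^\alpha)$.

Call a subset of the periodic lattice \emph{robust} if, at rate $\lambda$, it dies within time $2t$ with probability at most
\[
\rho=\exp(-c\eps t^\alpha)+Ne^{-L/5}.
\]
Supersets of robust sets are robust. By fact (iv), the infection from one site travels a distance $L/5$ within time $2\sqrt L$ with probability at most $e^{-L/5}$. Both stages above therefore transfer to the periodic lattice. Using monotonicity in $\lambda$, one site produces a robust set at time $t_1$ with probability at least $ct_1^{-2d}$.

Apply this to one infected site at each multiple of $t_1$. The probability of being alive at time $t$, without having been robust at one of these times, is at most
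\[
(1-ct_1^{-2d})^{\lfloor t/t_1\rfloor}\le e^{-ct_1}.
\]
The probability of being robust at one of these times and dying by time $2t$ is at most $\rho$. Since $t^\alpha\le t_1\le L$, the lemma follows.
\end{proof}

Assume that $\eps\ge L^{-\alpha/4}$. We split the runs into three classes.

\emph{Short runs.} Summing Lemma~\ref{lem:late} over $t=1,2,4,\dots$ gives
\begin{equation}
\EE[\tau^q;\tau\le\sqrt L]\le C\eps^{-q/\alpha}.
\label{eq:short}
\end{equation}

\emph{Intermediate runs.} The lemma is uniform in $A$. We may therefore apply it with $t=\sqrt L$ to the state at each multiple of $\sqrt L$. For every $T\ge\sqrt L$ this gives
\begin{equation}
\PP(\sqrt L<\tau\le T)\le CT\exp(-cL^{\alpha/4}).
\label{eq:mid}
\end{equation}

\emph{Long runs.} Take $T_1=L^{3d+5}$. Equations~\eqref{eq:lower} and \eqref{eq:mid}, together with fact (iv), give $\PP(\tau>T_1)\ge2/L$. Hence $G_{T_1}(y)\ge2L^{-d-1}$ for some site $y$.

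On the periodic lattice $M_s\le N$. By Lemma~\ref{lem:grad}, $G_{T_1}$ varies by at most $CL^{-d-3/2}$ over the whole lattice. So $G_{T_1}(y)\ge L^{-d-1}$ for every $y$. Following one infected site from each multiple of $T_1$, and summing over $y$, we find
\begin{equation}
\PP(\tau>jT_1\text{ and some site is never infected})\le N\exp(-jL^{-d-1}).
\label{eq:long}
\end{equation}

A finite run leaves some site uninfected, because $K\le N$. Put $T_2=L^{d+2}T_1$. For large $L$, Eq.~\eqref{eq:long} shows that finite runs with $\tau>T_2$ contribute at most $1$ to $\EE[\tau^q;\text{finite}]$. By Eq.~\eqref{eq:mid}, so do those with $\sqrt L<\tau\le T_2$. Together with Eqs.~\eqref{eq:short} and \eqref{eq:cond}, this proves Theorem~\ref{th:ls}(a).

\subsection{The peak and its dependence on the coverage threshold}

The threshold has entered only through the condition $2\le K\le N$. Its size controls the height of the peak. For bounded $K$, part (b) follows by considering the runs whose first event is a recovery, so let $K$ be large.

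Let $r$ be the largest integer with $(2r+1)^d<K$. Then $2r+1<L$, and $r$ is of order $K^{1/d}$. A run that stays in $B_r$ is finite and evolves as on $\Z^d$. Equation~\eqref{eq:space} thus shows that the order parameter of the method, the probability of an endemic run, is at most $CK^{-a/d}$ at $\lambda_c$.

With $T=r^{a/q}$, and the expectation taken on $\Z^d$, the same equation gives
\begin{equation}
h_p\ge\av{\tau^q}_{\lambda_c}\ge\EE[\min(\tau,T)^q]-CT^qr^{-a}=q\int_0^Tt^{q-1}\theta_t(\lambda_c)\,dt-C .
\label{eq:height}
\end{equation}
By Eq.~\eqref{eq:lower}, the integral is at least $c\ln T$ for $q=1$, and at least $cT^{q-1}$ for $q>1$.

For $d=1$ we use the usual hyperscaling argument \cite{Sakai}. Duality and independence give $G_{2t}(y)\le\theta_t^2$. By facts (iv) and (v),
\[
1\le M_{2t}\le C(1+t)\,\theta_t^2+\tfrac12 .
\]
Hence $\theta_t(\lambda_c)\ge c(1+t)^{-1/2}$, and the integral is at least $cT^{1/2}$. This proves Theorem~\ref{th:ls}(b).

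Finally, either $|\lambda_p-\lambda_c|<L^{-\alpha/4}$, or part (a) gives $h_p\le C|\lambda_p-\lambda_c|^{-q/\alpha}$. This is Eq.~\eqref{eq:main}. The stated rates follow from part (b) and $L\ge K^{1/d}$, and Theorem~\ref{th:ls} is proved.

\section{Conclusions}
\label{sec:concl}

We have proved that the lifespan method finds the critical point of the contact process on hypercubic lattices of any dimension. The result needs no scaling hypothesis and holds uniformly in the coverage threshold. The threshold may be the whole lattice or a vanishing fraction of it, as long as it diverges. The second moment of the lifespan, suggested in Ref.~\cite{Mata} for the case $\delta=1$, converges at a polynomial rate in every dimension. The proof also shows that the critical survival probability lies between two negative powers of time, and that the probability of ultimate survival obeys a H\"older bound at the transition.

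Our exponents are not sharp, and we do not prove that the scaling functions of Ref.~\cite{Mata} exist. For the mean lifespan in $d\ge2$, the unconditional rate is only logarithmic. By Eqs.~\eqref{eq:main} and \eqref{eq:height}, it becomes polynomial as soon as $\theta_t(\lambda_c)\ge ct^{-\delta}$ for some $\delta<1$. Such a bound is expected in $d=2$ and $d=3$, and proving it is a natural next step.

\begin{thebibliography}{99}
\bibitem{Marro} J. Marro and R. Dickman, \textit{Nonequilibrium Phase Transitions in Lattice Models} (Cambridge University Press, 1999).
\bibitem{Henkel} M. Henkel, H. Hinrichsen, and S. L\"ubeck, \textit{Non-Equilibrium Phase Transitions}, Vol.~1 (Springer, 2008).
\bibitem{deOliveira} M. M. de Oliveira and R. Dickman, Phys. Rev. E \textbf{71}, 016129 (2005).
\bibitem{Boguna} M. Bogu\~n\'a, C. Castellano, and R. Pastor-Satorras, Phys. Rev. Lett. \textbf{111}, 068701 (2013).
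\bibitem{Mata} A. S. Mata, M. Bogu\~n\'a, C. Castellano, and R. Pastor-Satorras, \textit{Lifespan method as a tool to study criticality in absorbing-state phase transitions}, arXiv:1411.5835.
\bibitem{Starnini} M. Starnini, J. P. Gleeson, and M. Bogu\~n\'a, \textit{Equivalence between non-Markovian and Markovian dynamics in epidemic spreading processes}, arXiv:1701.02805.
\bibitem{MataFerreira} A. S. Mata and S. C. Ferreira, \textit{Multiple phase transitions of the susceptible-infected-susceptible epidemic model on complex networks}, arXiv:1403.6670.
\bibitem{BG90} C. Bezuidenhout and G. Grimmett, Ann. Probab. \textbf{18}, 1462 (1990).
\bibitem{DTT} H. Duminil-Copin, V. Tassion, and A. Teixeira, \textit{The box-crossing property for critical two-dimensional oriented percolation}, arXiv:1610.10018.
\bibitem{HH} R. van der Hofstad and M. Holmes, Ann. Math. \textbf{178}, 665 (2013).
\bibitem{Feng} Y. Feng, \textit{Polynomial decay of the one-arm probability for critical percolation in dimensions three and higher}, arXiv:2612.24674.
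\bibitem{GLZ} H. Guo, X. Li, and Y. Zeng, \textit{Quasi-multiplicativity and scaling relations in three-dimensional critical percolation}, arXiv:2612.50439.
\bibitem{KN} G. Kozma and S. Nitzan, \textit{A reduction of the $\theta(p_c)=0$ problem to a conjectured inequality}, arXiv:2401.12397.
\bibitem{Swart} J. M. Swart, \textit{A simple proof of exponential decay of subcritical contact processes}, arXiv:1603.09142.
\bibitem{Liggett} T. M. Liggett, \textit{Stochastic Interacting Systems: Contact, Voter and Exclusion Processes} (Springer, 1999).
\bibitem{Durrett} R. Durrett, Ann. Probab. \textbf{12}, 999 (1984).
\bibitem{LSS} T. M. Liggett, R. H. Schonmann, and A. M. Stacey, Ann. Probab. \textbf{25}, 71 (1997).
\bibitem{Sakai} A. Sakai, J. Stat. Phys. \textbf{106}, 201 (2002).
\end{thebibliography}

\end{document}
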